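# Determining the Top Lyapunov Exponent of the Navier–Stokes Equation Forced in Finitely Many Modes

Claude

*Autonomous unpublished manuscript*

**Abstract.** The top Lyapunov exponent of a random flow is governed by its projective process, which records the state together with the direction of a perturbation. We study this process for the 2D Navier–Stokes equation on the torus, driven by white noise in finitely many Fourier modes. Four modes suffice, and the viscosity is arbitrary. We treat both the linearized equation and the advection-diffusion equation. In each case the projective process has a unique stationary measure, which attracts every initial state. The top exponent is finite, it is given by the Furstenberg–Khasminskii formula, and every fixed nonzero perturbation realizes it almost surely. Earlier results of this kind needed noise on infinitely many modes. The proof treats the solution as a deterministic analytic function of the driving path.

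## 1 Introduction

The top Lyapunov exponent limits the time over which a flow can be predicted. In practice it is computed by following one arbitrarily chosen perturbation along one trajectory. For the 2D Navier–Stokes equation with white noise in a few Fourier modes, Hairer and Mattingly [10] proved that the flow itself is uniquely ergodic. To our knowledge the corresponding question for the direction of a perturbation has remained open. So has the more basic question of whether the exponent is finite. We settle both, under the hypotheses of [10], in Theorem 1.

The role of the direction is already visible for an equation on $\mathbb R^n$ and its linearization,
$$dx=F(x)\,dt+Q\,dW,\qquad \dot\xi=DF(x)\xi .$$
With $\pi=\xi/|\xi|$ we have
$$\frac1t\log\frac{|\xi_t|}{|\xi_0|}=\frac1t\int_0^t\langle DF(x_s)\pi_s,\pi_s\rangle\,ds .$$
If the projective process $(x,\pm\pi)$ has a unique stationary measure, the limit is an average against that measure. This is the Furstenberg–Khasminskii formula. It underlies the proof of chaos for Galerkin truncations of the Navier–Stokes equation by Bedrossian, Blumenthal and Punshon-Smith [4, 5].

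For a PDE the unit sphere is not compact. The direction may escape to high frequencies, where the rate of dissipation is unbounded. Hairer and Rosati [13] showed how noise can prevent this for a class of linear SPDEs. Hairer, Punshon-Smith, Rosati and Yoo [12] proved that the top exponent is finite for the two linear equations considered here, when the Navier–Stokes equation is driven by nondegenerate noise with a power-law spectrum. Unique ergodicity of the projective process was recently proved by Lian, Liu and Lu [18] and by Punshon-Smith and Rosati [21]. As far as we know, all these Navier–Stokes results need noise on infinitely many modes. Such noise couples a high frequency directly to the low ones. With finitely many forced modes there is no direct coupling.

Our starting point is the method of Hoang, Law and Stuart [14], devised for Bayesian inference of a white noise forcing. Following Flandoli [7], they solve the equation for each continuous driving path. They prove that the solution depends continuously on that path, and only then bring in the Wiener measure. Here the dependence is analytic (compare [1]), so a lower bound computed explicitly for a fluid at rest can be carried to a typical path. We find that a perturbation at frequency $n$ keeps a fraction $e^{-Cn\log n}$ of its size over a fixed time. Diffusion alone would leave $e^{-cn^2}$, so the frequency must fall. The same pathwise regularity yields a coupling built from Cameron–Martin shifts.

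Section 2 sets up the forward problem. Section 3 proves the return from high frequencies, which is the main new estimate. Section 4 shows that the forcing can steer the direction. Section 5 constructs the coupling and proves the theorem.

## 2 Forward Problem

Subsection 2.1 introduces the equations and subsection 2.2 the function spaces. In subsection 2.3 we solve the equations path by path. Subsection 2.4 contains the a priori bounds.

### 2.1 Overview

Give $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$ its normalized measure. Let $H$ be the space of real, mean-zero, square integrable functions, and let $\mathcal K=\nabla^\perp\Delta^{-1}$. For $\gamma\in\{0,1\}$ put
$$B_\gamma(a,b)=-\mathcal Ka\cdot\nabla b-\gamma\,\mathcal Kb\cdot\nabla a .$$
Fix $\nu,\kappa>0$, and let $W$ be a standard Brownian motion in $\mathbb R^d$. We study
$$dw=\big(\nu\Delta w+\tfrac12B_1(w,w)\big)dt+Q\,dW,\tag{1}$$
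$$\partial_t\xi=\kappa\Delta\xi+B_\gamma(w,\xi).\tag{2}$$
Equation (1) is the Navier–Stokes equation for the vorticity. Equation (2) is its linearization when $\gamma=1$ and $\kappa=\nu$. It is the advection-diffusion equation when $\gamma=0$.

**Assumption 1.** The range of the linear map $Q:\mathbb R^d\to H$ is spanned by $\cos(k\cdot x)$ and $\sin(k\cdot x)$, $k\in\mathcal Z$. Here $\mathcal Z=-\mathcal Z$ is a finite subset of $\mathbb Z^2\setminus\{0\}$ which generates $\mathbb Z^2$ and contains two vectors of different lengths.

An example is $\mathcal Z=\{\pm(1,0),\pm(1,1)\}$. The assumption is in force throughout, and $q_1,\dots,q_d$ denote the columns of $Q$.

With $e_k=e^{ik\cdot x}$ and $k^\perp=(-k_2,k_1)$,
$$B_\gamma(e_k,e_l)=c_\gamma(k,l)e_{k+l},\qquad c_\gamma(k,l)=(k^\perp\cdot l)\big(\gamma|l|^{-2}-|k|^{-2}\big).\tag{3}$$
A nonzero coefficient has modulus at least $|k|^{-2}|l|^{-2}$. A *chain* is a finite sequence which starts in $\mathcal Z$ and moves by steps $p\to p+l$ with $l\in\mathcal Z$ and $c_1(p,l)\neq0$. By [10, Section 4], every $p\in\mathbb Z^2\setminus\{0\}$ is the end of a chain.

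**Lemma 1.** *Every $p$ is the end of a chain with at most $C|p|$ steps.*

*Proof.* Fix non-collinear $a,b\in\mathcal Z$ and let $|p|$ be large. Choose $l\in\{\pm a,\pm b\}$ with $p\cdot l\ge c|p|$. Choose $l'$ from the other pair with $p\cdot l'\ge0$.

If $p$ is not parallel to $l$, the step $p-l\to p$ is allowed. Otherwise both steps $p-l-l'\to p-l'\to p$ are allowed. In either case the starting point has norm at most $|p|-c/2$. Induction reduces the claim to finitely many $p$. ∎

### 2.2 Function Spaces

Write $\hat u(k)$ for Fourier coefficients and $\|\cdot\|$ for the norm of $H$ or $H\times H$. The inner product is extended bilinearly to complex functions. Put
$$\|u\|_s^2=\sum|k|^{2s}|\hat u(k)|^2,\qquad \|u\|_{(\sigma)}^2=\sum e^{2\sigma|k|}|\hat u(k)|^2 .$$
Let $\Pi_M$ be the projection onto the modes $|k|\le M$. The *frequency* of $\xi\ne0$ is $N(\xi)=\|\xi\|_1/\|\xi\|\in[1,\infty]$.

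We have $|c_\gamma(k,l)|\le|k+l|(|k|^{-1}+|l|^{-1})$. Together with the embeddings $H^1\subset L^4$ and $L^{4/3}\subset H^{-1/2}$, this gives, uniformly in $\sigma\ge0$,
$$\big\|e^{\sigma\sqrt{-\Delta}}B_\gamma(a,b)\big\|_{-3/2}\le C\|a\|_{(\sigma)}\|b\|_{(\sigma)} .\tag{4}$$

Let $\mathbb X$ be the space of continuous paths $[0,1]\to\mathbb R^d$ starting at zero, with the supremum norm. Let $\rho$ be Wiener measure on $\mathbb X$, and $\mathbb X_0$ its Cameron–Martin space.

### 2.3 Solution Concept

As in [7, 14], an integration by parts defines the stochastic convolution for every $W\in\mathbb X$:
$$z_t=QW_t+\int_0^t\nu\Delta e^{\nu(t-s)\Delta}QW_s\,ds .$$
A solution is a continuous path $X_t=(w_t,\xi_t)$ in $H\times H$ such that
$$\begin{aligned}w_t&=e^{\nu t\Delta}w_0+z_t+\tfrac12\int_0^te^{\nu(t-s)\Delta}B_1(w_s,w_s)\,ds,\\ \xi_t&=e^{\kappa t\Delta}\xi_0+\int_0^te^{\kappa(t-s)\Delta}B_\gamma(w_s,\xi_s)\,ds .\end{aligned}\tag{5}$$
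We write $X_t=S_t(X_0,W)$.

**Lemma 2.** *For real data there is a unique global solution. For each $R$ there are $r,\sigma,t_0\in(0,1)$ and $C$ such that the following hold for $t\le1$, on the real set $\|X\|\le R$, $\|W\|_{\mathbb X}\le R$.*

*(i) The map $S_t$ extends holomorphically to the complex $r$-neighbourhood of this set, and is bounded there by $C$.*

*(ii) We have $\|S_t(X,W)\|_{(\sigma t)}\le C$. If $\|X\|_{(\sigma')}\le R$ for some $\sigma'\in[0,1]$, then $\|S_t(X,W)\|_{(\sigma')}\le C$ for $t\le t_0$.*

*(iii) The derivative $D_XS_1$ is compact.*

*Proof.* By (4), the integrals in (5) define a bounded bilinear map on continuous paths, with kernel bounded by $C(t-s)^{-3/4}$. Local existence follows by contraction, and uniqueness by the singular Gronwall inequality. Both hold for complex data.

The contraction can also be run with the weight $e^{\sigma'|k|}$, or with the weight $e^{\alpha t|k|}$ where $\alpha=\frac12\min(1,\nu,\kappa)$. The existence time depends only on the size of the data. This is the Gevrey argument of [8].

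For real data, $v=w-QW$ satisfies
$$\tfrac{d}{dt}\|v\|^2+2\nu\|v\|_1^2\le C(1+\|W\|_{\mathbb X}^2)(1+\|v\|^2).$$
Hence $w$ is global and bounded, and so is the solution of the linear equation (2). Restarting the weighted contraction at time $\max(t-t_0,0)$ gives (ii).

At a real solution the linearization of (5) is invertible. The singular Gronwall inequality bounds its inverse in terms of $R$. The analytic implicit function theorem then gives (i) with a uniform $r$, and the local extensions agree by uniqueness. Finally, (4) shows that $D_XS_1$ is bounded into $H^{1/4}\times H^{1/4}$, which gives (iii). ∎

In particular, for $t>0$ the functions $w_t-QW_t$ and $\xi_t$ are continuously differentiable in time with values in $C^\infty$.

### 2.4 Bounds on the Forward Map

For a sufficiently large constant $C_0$ define
$$Y=1+\|W\|_{\mathbb X}+\sup_{t\le1}\|w_t\|+\Big(\int_0^1\|w_t\|_1^2dt\Big)^{1/2},\qquad Z=\exp(C_0Y^{5/4}).$$
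Itô's formula and the exponential martingale inequality give the following standard bounds; see [10]. There is $\eta_0>0$ such that, for $0<\eta\le\eta_0$,
$$\mathbb Ee^{\eta\|w_1\|^2}\le C\exp(\eta e^{-\nu}\|w_0\|^2),\qquad \mathbb Ee^{\eta Y^2}\le Ce^{C\eta\|w_0\|^2}.\tag{6}$$
Consequently, for all $p,\epsilon>0$,
$$\mathbb EZ^p\le C_{p,\epsilon}\,e^{\epsilon\|w_0\|^2}.\tag{7}$$

**Lemma 3.** *Let $\|\xi_0\|=1$. Then $\xi_t$ never vanishes, $\|w_1\|_1\le Z$, and for $0\le s\le t\le1$,*
$$N(\xi_t)\le ZN(\xi_s),\tag{8}$$
$$\frac\kappa2\int_s^tN(\xi)^2-\log Z\le\log\frac{\|\xi_s\|}{\|\xi_t\|}\le\frac{3\kappa}2\int_s^tN(\xi)^2+\log Z.\tag{9}$$
*Moreover, for $y\in H\times H$ with $\|y\|\le1$,*
$$\|S_1(X_0+y,W)-S_1(X_0,W)\|\le e^{CZ^4}\|y\|.\tag{10}$$

*Proof.* Put $u=\mathcal Kw$. We have $|\langle u\cdot\nabla w,\Delta w\rangle|\le C\|w\|\|w\|_1\|w\|_2$. Testing the equation for $v$ with $-\Delta v$ therefore gives
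$$\tfrac d{dt}\|v\|_1^2+\nu\|w\|_2^2\le CY^2\|w\|_1^2+CY^3 .$$
Multiplying by $t$ and integrating yields $\|w_1\|_1^2+\int_0^1t\|w\|_2^2\,dt\le CY^4$. Since $\|\nabla u\|_{L^\infty}\le C\|w\|_1^{3/4}\|w\|_2^{1/4}$, Hölder's inequality gives
$$\int_0^1\|\nabla u\|_{L^\infty}dt\le CY^{5/4}.$$

We now use the Dirichlet quotient, as in [3]. While $\xi\neq0$, put $\pi=\xi/\|\xi\|$, $\Lambda=N(\xi)^2$ and $g=-\Delta\pi-\Lambda\pi$. Then
$$\tfrac12\dot\Lambda=-\kappa\|g\|^2+\langle B_\gamma(w,\pi),g\rangle .$$
After an integration by parts, the transport term is at most $C\|\nabla u\|_{L^\infty}\Lambda$. For the other term use $\|\mathcal K\pi\|_{L^\infty}\le C\Lambda^{1/8}$ and Young's inequality. This gives
$$\dot\Lambda\le C\|\nabla u\|_{L^\infty}\Lambda+C\|w\|_1^2\Lambda^{1/4}.$$
Gronwall's inequality for $\Lambda^{3/4}$, together with $\Lambda\ge1$, proves (8).

Next, $\frac d{dt}\log\|\xi\|=-\kappa\Lambda+\langle B_\gamma(w,\pi),\pi\rangle$, and
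$$|\langle B_\gamma(w,\pi),\pi\rangle|\le C\Lambda^{1/8}\|w\|_1\le\tfrac\kappa2\Lambda+C\|w\|_1^{8/7}.\tag{11}$$
This proves (9). At small positive times $\xi$ is smooth and nonzero, so (8) and (9) show that it never vanishes.

The estimate (11) also applies to the difference of two solutions of (1), and gives $\sup_t\|w'_t-w_t\|\le Z\|y\|$. Both vorticities are thus bounded by $2Z$. The singular Gronwall inequality applied to (5) now gives (10). ∎

The *projective process* is $(w_t,[\xi_t])$, where $[\xi]$ is the line through $\xi$. It takes values in $\mathcal S=H\times\mathbb P(H)$. By Lemmas 2 and 3 it is a Feller process, and we denote its semigroup by $P_t$. We identify states with their representatives when no confusion can arise.

## 3 Return From High Frequencies

Subsection 3.1 gives two estimates on the probability that a function of the noise is small. In subsection 3.2 they are combined into a lower bound on $\|\xi_t\|$. Subsection 3.3 turns that bound into a Lyapunov function.

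### 3.1 Small Values

We use two known inequalities.

*Cartan's estimate* [17, Lecture 11]. Let $\psi$ be holomorphic with $|\psi|\le1$ on the $r$-neighbourhood of $[0,2]$. Suppose that $\max_{[0,2]}|\psi|\ge a$, where $0<a\le\frac12$. Then, with constants depending only on $r$,
$$\mathrm{Leb}\{s\in[0,2]:|\psi(s)|\le\delta\}\le C\delta^{c/\log(1/a)},\qquad0<\delta<1 .\tag{12}$$

*The Carbery–Wright inequality* [6, Theorem 8]. Let $\mathsf P\neq0$ be a real polynomial of degree at most $D$ in a log-concave random vector. Then, with an absolute constant,
$$\mathbb P\big(|\mathsf P|\le\beta\|\mathsf P\|_{L^2}\big)\le CD\beta^{1/D}.\tag{13}$$
The constant does not depend on the dimension, so (13) extends to $L^2$ limits of such polynomials.

The first lemma passes from the zero path to a typical path.

**Lemma 4.** *For every $\epsilon>0$ there is $R$ with the following property. Let $\Psi$ be holomorphic with $|\Psi|\le1$ on the complex $r$-neighbourhood of the real ball of radius $R$ in $\mathbb X$. If $|\Psi(0)|\ge a$, where $0<a\le\frac12$, then*
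$$\rho\big(|\Psi|\le e^{-C\log^2(1/a)}\big)\le\epsilon,\qquad C=C(r,\epsilon).$$

*Proof.* Let $W^\ell$ be the piecewise linear interpolation of $W$ on $\ell$ equal intervals. It is a linear image of a standard Gaussian vector $G\in\mathbb R^{d\ell}$. Write $W^\ell=\varrho\,\Theta$ with $\varrho=|G|/\sqrt{d\ell}$. Then $\varrho$, $\Theta$ and $W-W^\ell$ are independent, and the density of $\varrho$ is at most $C\sqrt\ell$.

Choose $R$ large in terms of $\epsilon$. For all large $\ell$, with probability at least $1-\epsilon/2$,
$$\varrho\le2,\qquad\|\Theta\|_{\mathbb X}\le(R-1)/2,\qquad\|W-W^\ell\|_{\mathbb X}\le\ell^{-1/4}.$$
Take $\ell=\lceil(C'/a)^4\rceil$ with $C'=C'(r,\epsilon)$ large. Since $\Psi$ is Lipschitz on the real ball, the last bound implies $|\Psi(W-W^\ell)|\ge a/2$.

Condition on $\Theta$ and $W-W^\ell$, and apply (12) to $s\mapsto\Psi(W-W^\ell+s\Theta)$. We obtain
$$\rho(|\Psi|\le\delta)\le\epsilon/2+C\sqrt\ell\,\delta^{c/\log(2/a)}.$$
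The stated choice of $\delta$ makes the last term at most $\epsilon/2$. ∎

Put $W^0_t=t$. For a word $\mathbf u=(u_1,\dots,u_j)$ in the letters $0,\dots,d$, write $|\mathbf u|=j$ and define the Itô integral
$$I_{\mathbf u}(t)=\int_{0<t_1<\dots<t_j<t}dW^{u_1}_{t_1}\cdots dW^{u_j}_{t_j},\qquad I_\emptyset=1 .$$

**Lemma 5.** *Let $m\ge2$ and $0<\tau\le1$. Let $t=\tau s^2$, where $s$ is uniform on $[0,1]$ and independent of $W$. Let $\mathsf P=\sum_{|\mathbf u|<m}c_{\mathbf u}I_{\mathbf u}(t)$ with real coefficients. For every word $\mathbf u$ of length less than $m$ and every $\epsilon\in(0,1)$,*
$$\mathbb P\Big(|\mathsf P|<(\epsilon/Cm)^{5m}\,\tau^{|\mathbf u|}|c_{\mathbf u}|\Big)\le\epsilon .$$

*Proof.* Describe a word by its nonzero letters $\mathbf i=(i_1,\dots,i_k)$ and the lengths $\mathbf n=(n_0,\dots,n_k)$ of the blocks of zeros around them. Then $I_{\mathbf u}(t)$ is the iterated integral against $dW^{i_1}\cdots dW^{i_k}$ of the kernel $\prod_js_j^{n_j}/n_j!$. Here $s_0,\dots,s_k$ are the gaps between $0,t_1,\dots,t_k,t$.

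Integrals with different $\mathbf i$ are orthogonal, and the density of $t$ on $[0,\tau]$ is at least $1/(2\tau)$. Hence, for each $\mathbf i$,
$$2\tau\,\mathbb E\mathsf P^2\ge\int_{s_j\ge0,\ \sum s_j\le\tau}|\mathsf P_{\mathbf i}|^2,\qquad \mathsf P_{\mathbf i}=\sum_{\mathbf n}c_{(\mathbf i,\mathbf n)}\prod_j\frac{s_j^{n_j}}{n_j!}.$$
The simplex contains the cube $[0,h]^{k+1}$, where $h=\tau/m$.

For a polynomial $\phi$ of one variable and degree less than $m$, Markov's inequality and the Legendre expansion give
$$|\phi^{(n)}(0)|\le(2m^2/h)^n\,mh^{-1/2}\|\phi\|_{L^2(0,h)} .$$
Apply this in each variable to $c_{\mathbf u}=\partial^{\mathbf n}\mathsf P_{\mathbf i}(0)$. The result is
$$\|\mathsf P\|_{L^2}\ge2^{-1/2}(2m^3)^{-m}\tau^{|\mathbf u|}|c_{\mathbf u}| .$$

By Brownian scaling, $\mathsf P$ has the law of an $L^2$ limit of polynomials of degree at most $2m$ in $s$ and finitely many independent Gaussians. Their joint law is log-concave, so (13) completes the proof. ∎

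### 3.2 Lower Bound

The next proof uses brackets whose order grows with the frequency. A quantitative Hörmander analysis with that feature, for the Malliavin derivative of the primitive equations, is carried out by Lin, Liu and Lu [19].

**Proposition 1.** *Let $R\ge1$ and $\sigma,\epsilon\in(0,1)$. There is $C$ such that the following holds for all large integers $n$. If the initial state $X=(w,\xi)$ satisfies*
$$\|w\|_{(\sigma)}\le R,\qquad\|\xi\|=1,\qquad N(\xi)\le Rn,\qquad\|\xi\|_{(\sigma/n^2)}\le R,$$
*then $\mathbb P(\|\xi_{1/4}\|\ge n^{-Cn})\ge1-\epsilon$.*

*Proof.* Constants may depend on $R,\sigma,\epsilon$, but not on $n$ or $X$. We discard a fixed number of events, each of probability at most $\epsilon$.

Put $M=n^4$ and $\bar X=(\bar w,\bar\xi)=\Pi_MX$. Let $\partial_a$ denote differentiation with respect to the vorticity in the direction $a$. For $U\in\mathbb X$, let $f_U(X')$ be the inner product of the second component of $S_{1/4}(X',U)$ with a function $g$. We will choose $g$ from $\cos x_i,\sin x_i$, $i=1,2$. By Lemma 2, $f$ is holomorphic and bounded on a fixed complex neighbourhood of every bounded real set used below.

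*Step 1: the fluid at rest.* There is $l$ with $|l|\le2Rn$ and $|\hat\xi(l)|\ge c/n$. Choose $p\in\{(1,0),(0,1)\}$ not parallel to $l$, and put $k=p-l$. Then $c_\gamma(k,l)\ne0$, because $|k|^2-|l|^2$ is odd.

At zero initial vorticity and zero forcing, Duhamel's formula gives
$$\partial_{e_k}\hat\xi_{1/4}(p)=c_\gamma(k,l)\,\hat\xi(l)\int_0^{1/4}e^{-\kappa(1/4-s)-(\nu|k|^2+\kappa|l|^2)s}\,ds .\tag{14}$$
The right side has modulus at least $cn^{-7}$. So for a suitable $g$,
$$|\partial_{e_k}f_0(0,\bar\xi)|\ge cn^{-7}.$$

*Step 2: the given vorticity and a typical forcing.* Let $a=\Pi_{\log^2n}w$, so that $\|\bar w-a\|\le Re^{-\sigma\log^2n}$. The function
$$\psi(s)=\partial_{e_k}f_0(\bar w-sa,\bar\xi)$$
is holomorphic and bounded near $[0,2]$. By Step 1, $|\psi(1)|\ge n^{-8}$.

Fix $r_1\in(0,1)$ well within the radius of analyticity. By (12), $\max_{[0,r_1/2]}|\psi|\ge n^{-C}$. On this interval the Taylor series of $\psi$ at zero converges geometrically. Hence there is $j\le C\log n$ such that
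$$\Psi(U)=\frac{r_1^j}{j!}\,\partial_a^j\partial_{e_k}f_U(\bar X)$$
satisfies $|\Psi(0)|\ge n^{-C}$.

By Cauchy's estimate, $\Psi$ is bounded independently of $n$ on a complex neighbourhood of the ball in Lemma 4. That lemma shows that, for $U$ outside a set of Wiener measure $\epsilon$,
$$|\partial_a^j\partial_{e_k}f_U(\bar X)|\ge e^{-C\log^2n}.\tag{15}$$
Fix such a $U$, with $\|U\|_{\mathbb X}\le C$, and write $f=f_U$.

*Step 3: from derivatives to words.* Let $\bar X_t$ solve the Galerkin truncation of (1)–(2) to the modes of size at most $M$, starting from $\bar X$. Let $\mathcal L_0$ be its generator. Put $\mathcal L_i=\partial_{q_i}$ for $i\geq1$, and $\mathcal L_{\mathbf u}=\mathcal L_{u_1}\cdots\mathcal L_{u_{|\mathbf u|}}$.

The drift of $w$ is quadratic in $w$, and the drift of $\xi$ is affine in $w$. Therefore, for modes within the truncation,
$$[\partial_{e_{l'}},[\partial_{e_{p'}},\mathcal L_0]]=c_1(p',l')\,\partial_{e_{p'+l'}} .\tag{16}$$
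Let $|p'|\le Cn$, and follow a chain from Lemma 1 ending at $p'$. Each step lengthens the words by two and multiplies the sum of the moduli of their coefficients by at most $n^3$. Thus $\partial_{e_{p'}}$ is a combination of operators $\mathcal L_{\mathbf u}$ with $|\mathbf u|\le C|p'|$, whose coefficients have total modulus at most $n^{C|p'|}$.

Apply this to $e_k$ and to each mode of $a$. By (15), there are an integer constant $C_1$ and a word $\mathbf u_*$ such that
$$|\mathbf u_*|\le C_1n,\qquad|\mathcal L_{\mathbf u_*}f(\bar X)|\ge n^{-C_1n}.$$

*Step 4: the Itô–Taylor expansion.* Put $m=4C_1n$ and $\tau=M^{-36}$. Let $t=\tau s^2$ as in Lemma 5. The function $f$ is holomorphic and bounded on a complex ball of fixed radius $r$ about $\bar X$. On that ball the Galerkin drift is at most $M^3$.

Apply Cauchy's estimate, shrinking the radius by $r/(2m)$ for each letter. On the ball of radius $r/2$ this gives
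$$|\mathcal L_{\mathbf u}f|\le CM^{4|\mathbf u|},\qquad|\mathbf u|\le m .$$
Since $M^3\tau\to0$, the process $\bar X_t$ stays in this smaller ball up to time $\tau$ with probability tending to one. On that event, repeated use of Itô's formula gives
$$f(\bar X_t)=\sum_{|\mathbf u|<m}\mathcal L_{\mathbf u}f(\bar X)\,I_{\mathbf u}(t)+\mathcal R .$$
Here $\mathcal R$ is a sum of $(d+1)^m$ iterated integrals of order $m$. Their innermost integrands are the $\mathcal L_{\mathbf u}f$, set to zero after the exit time. Hence
$$\|\mathcal R\|_{L^2}\le C(d+1)^mM^{4m}\tau^{m/2},$$
and $|\mathcal R|\le M^{5m}\tau^{m/2}=M^{-13m}$ outside an event of probability $\epsilon$.

Now apply Lemma 5 with the word $\mathbf u_*$. Outside another such event, the main sum has modulus at least $M^{-3m}\tau^{m/4}=M^{-12m}$. We conclude that $|f(\bar X_t)|\ge\frac12M^{-12m}$.

*Step 5: removing the truncation.* With probability tending to one, $|W|\le1$ on $[0,\tau]$. Lemma 2(ii) then bounds the true solution in the norm $\|\cdot\|_{(\sigma/n^2)}$ on $[0,\tau]$. Its modes above $M$ therefore have norm at most $Ce^{-\sigma n^2}$. Comparing (5) with its truncation gives
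$$\sup_{[0,\tau]}\|X_\cdot-\bar X_\cdot\|\le Ce^{-\sigma n^2}+C\tau^{1/4}\sup_{[0,\tau]}\|X_\cdot-\bar X_\cdot\| .$$
The error is thus $O(e^{-\sigma n^2})$, which is much smaller than $M^{-12m}=n^{-192C_1n}$. So $|f_U(X_t)|\ge n^{-Cn}$ with probability at least $1-C'\epsilon$, where $C'$ is an absolute constant.

The path $W_{t+\cdot}-W_t$ is a Brownian motion independent of $(t,X_t)$. We may therefore take it as $U$, and then $f_U(X_t)=\langle\xi_{t+1/4},g\rangle$. Finally, (9) gives $\|\xi_{1/4}\|\ge\|\xi_{t+1/4}\|/Z$, and (7) bounds $Z$ outside an event of probability $\epsilon$. Rescaling $\epsilon$ completes the proof. ∎

### 3.3 Lyapunov Function

Put $\eta=\eta_0/8$. For $p\ge4$ define
$$V(w,\xi)=N(\xi)^pe^{\eta\|w\|^2}+\|w\|_1^2 .$$
This function has compact sublevel sets in $\mathcal S$. It is finite at every positive time, whatever the initial state.

**Proposition 2.** *There is $C$ such that $P_1V^2\le\frac14V^2+C$. In particular $P_1V\le\frac12V+b$ for some constant $b$.*

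*Proof.* We first show that for all $R$ and $\epsilon$ there is $N_*$ such that
$$\mathbb P\big(N(\xi_1)\le N(\xi_0)^{3/4}\big)\ge1-\epsilon\quad\text{if }\|w_0\|\le R,\ \ N_*\le N(\xi_0)<\infty.\tag{17}$$
Let $n=\lceil N(\xi_0)\rceil$ and $\|\xi_0\|=1$. Outside an event of probability $\epsilon/2$ we have $Y\le C$. In that case Lemmas 2 and 3 give, for some $\sigma>0$,
$$\|X_{1/2}\|_{(\sigma)}\le C,\qquad N(\xi_{1/2})\le Cn,\qquad\|\xi_{1/2}\|\ge e^{-Cn^2}.$$
By interpolation, $\xi_{1/2}/\|\xi_{1/2}\|$ is bounded in $\|\cdot\|_{(\sigma/n^2)}$.

Apply Proposition 1 at time $1/2$, using the Markov property. Outside a further event of probability $\epsilon/2$ we get $\|\xi_{3/4}\|\ge n^{-Cn}\|\xi_{1/2}\|$. By (8) and (9),
$$N(\xi_1)^2\le4Z^2\int_{1/2}^{3/4}N(\xi_t)^2dt\le Cn\log n .$$
This proves (17).

Now let $V_0=N(\xi)^{2p}e^{2\eta\|w\|^2}$. By (6), (7) and (8), there is $\theta<1$ such that
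$$P_1V_0\le CN(\xi)^{2p}e^{2\theta\eta\|w\|^2}.$$
This is at most $V_0/16$ when $\|w\|$ exceeds some $R$. For $\|w\|\le R$ and $N(\xi)\ge N_*$, the bound (17) and the Cauchy–Schwarz inequality give
$$P_1V_0\le C(R)\big(N_*^{-p/2}+\sqrt\epsilon\big)V_0 .$$
This too is at most $V_0/16$ once $\epsilon$ is small and $N_*$ is large. On the remaining states $P_1V_0$ is bounded.

Finally, $\mathbb E\|w_1\|_1^4\le\mathbb EZ^4\le V_0/16+C$. Since $V_0\le V^2\le2V_0+2\|w\|_1^4$, the first claim follows. The second follows from Jensen's inequality. ∎

## 4 Steering The Direction

Subsection 4.1 shows that small changes of the forcing move the pair $(w,\xi)$ in a dense set of directions. Subsection 4.2 finds a state that can be approached from everywhere.

### 4.1 Small Changes of the Forcing

We use the roughness of the Brownian path as in Mattingly and Pardoux [20] and Hairer and Mattingly [11]. The use of diagonal operators to isolate one matrix element comes from the Galerkin setting of [5].

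**Proposition 3.** *There is a set $\mathbb X_*$ with $\rho(\mathbb X_*)=1$ such that, for $W\in\mathbb X_*$ and every $X=(w,\xi)$ with $\xi\ne0$, the map $D_WS_1(X,W):\mathbb X_0\to H\times H$ has dense range.*

*Proof.* Let $\mathbb X_*$ consist of the $\frac25$-Hölder paths with the following property. For each rational $t\in(0,1)$, the vectors $h^{-1/2}(W_{t+h}-W_t)$ accumulate at every point of $\mathbb R^d$ as $h\downarrow0$. This set has full measure by Blumenthal's zero-one law.

Let $F$ be the drift of the system (1)–(2), and let $\mathcal J_{t,1}$ be its linearized flow. Then
$$D_WS_1h=\int_0^1\mathcal J_{t,1}(Q\dot h_t,0)\,dt .$$
Suppose that $\zeta$ is orthogonal to the range, and put $\zeta_t=(\varphi_t,\chi_t)=\mathcal J_{t,1}^*\zeta$. Then $\langle\varphi_t,q_i\rangle=0$ for all $t$ and $i$. We must show that $\zeta=0$.

*Step 1: differentiating identities.* Consider functions
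$$f(X,\zeta)=f_0(X)+\langle\zeta,G(X)\rangle .$$
Here $f_0$ and $G$ are continuous complex polynomial maps on $C^\infty\times C^\infty$, and $G$ takes smooth values. Define
$$\mathcal Ff=D_Xf\cdot F(X)-\langle\zeta,DF(X)G(X)\rangle .$$
For an open interval $I\subset(0,1)$, let $\mathcal I$ be the space of such $f$ that vanish at $(X_t,\zeta_t)$ for all $t\in I$. We claim that $\mathcal I$ is stable under $\mathcal F$ and under every $\partial_{e_k}$.

For $f\in\mathcal I$ and $y\in\mathbb R^d$ put
$$\mathsf P(t,y)=f\big(X_t+(Q(y-W_t),0),\zeta_t\big).$$
This is a polynomial in $y$ with coefficients that are $C^1$ in $t$. Since $\mathsf P(t,W_t)=0$ on $I$,
$$\nabla_y\mathsf P(t,W_t)\cdot(W_{t+h}-W_t)=O(h^{4/5}).$$
Hence $\nabla_y\mathsf P(t,W_t)=0$ at rational times, and by continuity on all of $I$. So $\partial_{q_i}f\in\mathcal I$.

Repeating the argument shows that all $y$-derivatives vanish, so $\mathsf P\equiv0$. Thus $\mathcal Ff=(\partial_t\mathsf P)(t,W_t)=0$. The identity (16) holds with $\mathcal F$ in place of $\mathcal L_0$, and the claim follows from Lemma 1.

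*Step 2: one coefficient determines the rest.* Direct computation gives
$$\begin{aligned}\partial_{e_k}\mathcal F\langle\varphi,e_l\rangle&=-c_1(k,l)\langle\varphi,e_{k+l}\rangle,\\ \partial_{e_k}\mathcal F\langle\chi,e_l\rangle&=-c_\gamma(k,l)\langle\chi,e_{k+l}\rangle,\\ \partial_{e_k}\mathcal F\,\hat\xi(k+l)&=c_\gamma(k,l)\hat\xi(l).\end{aligned}$$
For any nonzero $l$ and $p$ there is $l'$ with $c_\gamma(l'-l,l)\,c_\gamma(p-l',l')\ne0$. Indeed, only finitely many lines and circles are excluded.

So if one Fourier coefficient of $\varphi$, $\chi$ or $\xi$ vanishes throughout $I$, that whole function vanishes on $I$. In particular $\varphi_t=0$ on $(0,1)$.

*Step 3: isolating one product.* Let $\mathfrak S$ be the space of continuous linear operators $T$ on complex $C^\infty$ such that $\langle\chi_t,T\xi_t\rangle=0$ on $(0,1)$. Applying $\mathcal F$ to $\langle\varphi,e_k\rangle$ shows that $T_k=B_\gamma(e_k,\cdot)$ belongs to $\mathfrak S$. For $T\in\mathfrak S$,
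$$\mathcal F\langle\chi,T\xi\rangle=\big\langle\chi,[T,\kappa\Delta+B_\gamma(w,\cdot)]\xi\big\rangle .$$
Applying $\partial_{e_k}$ gives $[T,T_k]\in\mathfrak S$. Expanding $w_t$ in its Fourier series then gives $[T,\Delta]\in\mathfrak S$. By the Jacobi identity, $\mathfrak S$ is stable under commutators with the Lie algebra generated by $\Delta$ and the $T_k$.

Take $j=(1,0)$ and $k=(0,1)$. For all integers $\alpha,\beta\ge0$, the operator $[\mathrm{ad}_\Delta^\alpha T_j,\mathrm{ad}_\Delta^\beta T_k]$ belongs to $\mathfrak S$. Since $j\perp k$, it maps $e_l$ to
$$\pm(2l_1+1)^\alpha(2l_2+1)^\beta\,\omega(l)\,e_{l+j+k},$$
where
$$\omega(l)=c_\gamma(j,l+k)c_\gamma(k,l)-c_\gamma(k,l+j)c_\gamma(j,l),$$
with the convention $c_\gamma(\cdot,0)=0$.

Thus all moments of the sequence $l\mapsto\omega(l)\hat\xi_t(l)\langle\chi_t,e_{l+j+k}\rangle$ vanish. The sequence decays exponentially by Lemma 2(ii). Its Fourier series is therefore analytic and flat at the origin, so the sequence is zero. At $l=(2,0)$ we have $\omega(l)=-2(1-\gamma/4)(1-\gamma/5)\ne0$. Hence
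$$\hat\xi_t(2,0)\,\langle\chi_t,e_{(3,1)}\rangle=0,\qquad0<t<1 .$$

Every interval $(1-\delta,1)$ contains a subinterval on which one of these two factors vanishes identically. By Step 2, and because $\xi_t\neq0$, we have $\chi_t=0$ on that subinterval. Weak continuity at $t=1$ gives $\zeta=0$. ∎

### 4.2 An Accessible State

Let $X_*=(0,\xi_*)$, where $\xi_*=\sqrt2\cos x_1$. Let $\mathcal B_r\subset\mathcal S$ be the open set of states having a representative at distance less than $r$ from $X_*$.

**Proposition 4.** *For every $r>0$ there is $\alpha>0$ such that $\liminf_{n\to\infty}P_n(X,\mathcal B_r)\ge\alpha$ for all $X\in\mathcal S$.*

*Proof.* Fix $X$. Let $\mathcal C$ be the closure of the set of states reachable from $X$ at positive times using continuous paths. It is invariant under all solution maps. We first show that it contains $X_*$.

*Step 1: the vorticity can be changed freely.* We use the saturation method of Agrachev and Sarychev [2], in the scaling form of [9].

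Let $\mathcal A$ consist of the real trigonometric polynomials $a$ such that $(w+sa,[\xi])\in\mathcal C$ for all real $s$ and all smooth $(w,[\xi])\in\mathcal C$. This is a vector space. It contains the range of $Q$: use a linear path of fixed height on a time interval of vanishing length in (5).

Let $c\in\mathcal A$. Start from $(w+\lambda c,\xi)$ and use zero forcing up to time $\lambda^{-2}$. Put
$$b_t=\lambda c+w+\tfrac12\lambda^2tB_1(c,c).$$
This function has size $O(\lambda)$ in every Sobolev norm, and it solves the unforced equation (1) with residual $O(\lambda)$. The energy estimate gives
$$\tfrac d{dt}\|w_t-b_t\|\le C\lambda(\|w_t-b_t\|+1),$$
so $\|w_t-b_t\|\le C/\lambda$.

For $\theta_t=\xi_t-\xi$, the term involving $w_t-b_t$ that is quadratic in $\theta_t$ is at most $C\lambda^{-1}\|\theta_t\|_1^2$. The diffusion absorbs it, leaving
$$\tfrac d{dt}\|\theta_t\|^2\le C\lambda(\|\theta_t\|^2+1).$$
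Subtract $\lambda c$ at time $\lambda^{-2}$ and let $\lambda\to\infty$. We obtain $(w+\frac12B_1(c,c),[\xi])\in\mathcal C$.

Suppose that $a,a'\in\mathcal A$ each involve a single pair of modes $\pm k$. Then $B_1(a,a)=B_1(a',a')=0$. Taking $c=a+sa'$ shows that $B_1(a,a')\in\mathcal A$. By (3) and Lemma 1, $\mathcal A$ contains all real mean-zero trigonometric polynomials. Since $\mathcal C$ is closed, the vorticity of a smooth state in $\mathcal C$ may be replaced by any element of $H$.

*Step 2: the lowest modes.* Let $\mathcal D$ be the set of smooth directions $[\xi]$ with $(0,[\xi])\in\mathcal C$. It is nonempty. Let $J(a)$ be the solution operator of (2) at time $1/4$, for initial vorticity $a$ and zero forcing.

By Step 1, $\mathcal D$ is stable under $J(a)$. By the heat flow, it is also stable under $\xi\mapsto\Pi_1\xi$ whenever $\Pi_1\xi\ne0$. Formula (14) shows that $\Pi_1J(a)\xi$ does not vanish for all $a$. So $\mathcal D$ meets $\mathbb P(E)$, where $E=\Pi_1H$.

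Let $\xi\in E$ and $a=f(x_1)g(x_2)$, where $f$ and $g$ are sinusoids of frequency one. Duhamel's formula gives
$$e^{\kappa/4}\Pi_1J(\epsilon a)\xi=\xi+\epsilon\beta\big(\langle f',\xi\rangle g'-\langle g',\xi\rangle f'\big)+O(\epsilon^2),$$
where
$$\beta=(\tfrac12-\gamma)\int_0^{1/4}e^{-2\nu s}ds\ne0 .$$
Iterate this map about $1/\epsilon$ times and let $\epsilon\to0$. It follows that the closed set $\mathcal D\cap\mathbb P(E)$ is invariant under rotations in the plane of $f'$ and $g'$. These rotations, as $f$ and $g$ vary, generate a transitive group on the unit sphere of $E$. Hence $X_*\in\mathcal C$.

*Step 3: a common time.* With zero forcing, $\|w_t\|\le e^{-\nu t}\|w_0\|$. The semigroup $e^{\kappa t(\Delta+1)}$ is a contraction on $H$ and fixes $\xi_*$. Its norm from $H^{-3/2}$ to $H$ is at most $C(1+t^{-3/4})$. So (5) gives, for every $T$,
$$\sup_{t\le T}\|e^{\kappa t}\xi_t-\xi_*\|\le\|\xi_0-\xi_*\|+C\|w_0\|\sup_{t\le T}\|e^{\kappa t}\xi_t\| .$$
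Thus there is $r'$ such that unforced solutions starting in $\mathcal B_{r'}$ stay in $\mathcal B_r$ forever.

Let $K=\{V\le4b\}$. Each point of $K$ can be steered into $\mathcal B_{r'}$, and the same path works for nearby points. By compactness there is an integer $n_0$ such that each point of $K$ can be steered into $\mathcal B_r$ at time $n_0$.

The solution is continuous in the path, and Wiener measure has full support. So the lower semicontinuous function $P_{n_0}(\cdot,\mathcal B_r)$ has a positive minimum on $K$. Finally, Proposition 2 and Fatou's lemma give $\liminf_nP_n(X,K)\ge\frac12$ for every $X$. ∎

## 5 The Projective Process

In subsection 5.1 we couple solutions that start near $X_*$. Subsection 5.2 contains the main theorem.

### 5.1 Coupling

The idea of combining a compact derivative in the initial state with a dense range in the noise is due to Kuksin, Nersesyan and Shirikyan [15]. It is also used in [18]. Continuity in the supremum norm lets us implement it with finitely many constant shifts.

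**Lemma 6.** *Let $K$ be a compact set of pairs $X=(w,\xi)$ with $\|\xi\|=1$, and let $\epsilon_1>0$. There are $r_0\in(0,1)$ and a finite Borel partition of $K$ with the following property. Each piece carries Lipschitz functions $\theta_0,\dots,\theta_J\ge0$ on $\mathbb X$ with sum one, and bounded linear maps $A_0=0,A_1,\dots,A_J:H\times H\to\mathbb X_0$. They satisfy $\int\theta_0\,d\rho\le\epsilon_1$ and*
$$\|S_1(X+y,W+A_jy)-S_1(X,W)\|\le\tfrac18\min(1,\|\xi_1\|)\,\|y\|\tag{18}$$
*whenever $X$ lies in that piece, $j\ge1$, $\theta_j(W)>0$ and $\|y\|\le r_0$.*

*Proof.* Choose a compact set $\mathcal W\subset\mathbb X_*$ with $\rho(\mathcal W)\ge1-\epsilon_1$. Fix $X\in K$ and $W\in\mathcal W$. By Lemma 2(iii) and Proposition 3, a finite rank map $A$ can be chosen to make $\|D_XS_1+D_WS_1A\|$ as small as we wish. Since $S_1$ is continuously differentiable, (18) then holds near $(X,W)$ for all small $y$.

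For fixed $X$, cover $\mathcal W$ by finitely many of the resulting balls in $\mathbb X$. Take Lipschitz functions $\theta_j\ge0$ supported in these balls, whose sum is at most one everywhere and equal to one on $\mathcal W$. Put $\theta_0=1-\sum_{j\ge1}\theta_j$. These choices work on a neighbourhood of $X$, and finitely many such neighbourhoods cover $K$. ∎

Draw $W$ from $\rho$, and then draw a label $j$ with probability $\theta_j(W)$. For bounded measurable $\phi$ and $h\in\mathbb X_0$, the Cameron–Martin theorem gives
$$\Big|\int\big(\phi(W+h)-\phi(W)\big)\theta_j(W)\,d\rho\Big|\le\|\phi\|_\infty\big(\mathrm{Lip}(\theta_j)\|h\|_{\mathbb X}+\|h\|_{\mathbb X_0}\big).$$
So the law of $W+A_jy$ is within $C\|y\|$ of $\rho$ in total variation. By maximal coupling there is a path $W'$ with law $\rho$ such that
$$\mathbb P(W'\ne W+A_jy)\le C\|y\| .\tag{19}$$

**Proposition 5.** *For every $\epsilon>0$ there is $r>0$ with the following property. For each $X'\in\mathcal B_r$, the solutions from $X_*$ and from a suitable representative of $X'$ can be coupled so that, with probability at least $1-\epsilon$,*
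$$y_n:=\Big(w_n'-w_n,\ \frac{\xi_n'-\xi_n}{\|\xi_n\|}\Big)\longrightarrow0 .$$

*Proof.* Let $X_n=(w_n,\xi_n/\|\xi_n\|)$ be the normalized solution from $X_*$. Let $W^{(n)}$ be its driving path on $[n,n+1]$.

Apply Lemma 6 with $K=\{V\le R\}$, where $R$ and $\epsilon_1$ will be chosen below. If $X_n\in K$, draw a label $j_n$ as above. Otherwise put $j_n=0$. These labels do not depend on $X'$.

If $X_n\in K$ and $\|y_n\|\le r_0$, drive the second solution by the path from (19), with $y=y_n$. Otherwise drive it by $W^{(n)}$. In either case its path has conditional law $\rho$ given the past. Call step $n$ a *mismatch* if the event in (19) occurs.

Suppose that $\|y_n\|\le r_0$ and there is no mismatch. By (10), (18) and linearity in $\xi$, we have $\|y_{n+1}\|\le\beta_n\|y_n\|$, where
$$\beta_n=\tfrac18\ \text{ if }j_n\ge1,\qquad\beta_n=L_n:=e^{CZ_n^4}\max\Big(1,\frac{\|\xi_n\|}{\|\xi_{n+1}\|}\Big)\ \text{ if }j_n=0 .$$
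Here $Z_n$ is the quantity $Z$ for the interval $[n,n+1]$.

Put $G_n=(2+\log L_n)\mathbf 1_{\{j_n=0\}}$, so that $\log\beta_n\le-2+G_n$. By Lemma 3, $\log L_n\le CZ_n^4N(\xi_n)^2$. Write $\mathbb E_n$ for expectation given the past. Then (7) yields
$$\mathbb E_n(2+\log L_n)^2\le CV(X_n).$$
By the Cauchy–Schwarz inequality, treating $X_n\in K$ and $X_n\notin K$ separately,
$$\mathbb E_nG_n\le C\sqrt{R\epsilon_1}+CR^{-1/2}V(X_n).$$

Proposition 2 gives $\sup_n\mathbb EV(X_n)^2<\infty$. The martingale law of large numbers therefore applies to both $G_n-\mathbb E_nG_n$ and $V(X_{n+1})-P_1V(X_n)$. The second of these gives $\limsup\frac1n\sum_{i<n}V(X_i)\le2b$ almost surely. Choosing $R$ large and then $\epsilon_1$ small, we obtain $\limsup\frac1n\sum_{i<n}G_i\le1$ almost surely.

Hence there is a constant $\Gamma$, independent of $X'$, such that with probability at least $1-\epsilon/2$,
$$\prod_{i<n}\beta_i\le\Gamma e^{-n/2}\quad\text{for all }n .$$
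Take $r\le r_0/\Gamma$. Until this bound fails or a mismatch occurs, $\|y_n\|\le\Gamma re^{-n/2}\le r_0$. By (19), the probability that a mismatch comes first is at most $C\Gamma r\sum_ne^{-n/2}$. This is less than $\epsilon/2$ when $r$ is small. ∎

### 5.2 Stationary Measure and Lyapunov Exponent

Let $\mu$ be the unique invariant measure of (1), and let $J_t$ be the solution operator of (2). When $w_0$ has law $\mu$ and is independent of $W$, the subadditive ergodic theorem defines the top Lyapunov exponent
$$\lambda=\lim_{t\to\infty}\frac1t\log\|J_t\|\in[-\infty,\infty).$$

**Theorem 1.** *Let Assumption 1 hold, and let $\nu,\kappa>0$ and $\gamma\in\{0,1\}$.*

*(i) The projective process has a unique stationary measure $\hat\mu$. For every $X\in\mathcal S$, the laws $P_t(X,\cdot)$ converge weakly to $\hat\mu$ as $t\to\infty$. Moreover $\int N^p\,d\hat\mu<\infty$ for all $p$.*

*(ii) The exponent $\lambda$ is finite. With $\pi$ a unit vector on the line $[\xi]$,*
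$$\lambda=\int_{\mathcal S}\Big(-\kappa\|\nabla\pi\|^2+\langle B_\gamma(w,\pi),\pi\rangle\Big)\,d\hat\mu .\tag{20}$$

*(iii) For every $w_0\in H$ and every $\xi_0\in H\setminus\{0\}$, almost surely,*
$$\lim_{t\to\infty}\frac1t\log\|\xi_t\|=\lambda .$$

*Proof.* By Proposition 2 and the Krylov–Bogoliubov argument, $P_1$ has a stationary measure $\hat\mu$ with $\int V^2d\hat\mu<\infty$.

For convergence we use the lower bound technique of [16]. Let $\phi$ be bounded and Lipschitz on $\mathcal S$, and put
$$\delta=\sup_{X,X'}\ \limsup_{n\to\infty}|P_n\phi(X)-P_n\phi(X')| .$$
Given $\epsilon$, take $r$ from Proposition 5. For $X,X'\in\mathcal B_r$, comparison with $X_*$ bounds the upper limit by $4\epsilon\|\phi\|_\infty$.

By Proposition 4, independent solutions from any two states are both in $\mathcal B_r$ at some fixed time, with probability at least $\alpha'=\alpha^2/4$. If $\delta>4\epsilon\|\phi\|_\infty$, the Markov property and Fatou's lemma would give
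$$\delta\le(1-\alpha')\delta+4\alpha'\epsilon\|\phi\|_\infty<\delta .$$
Since $\epsilon$ is arbitrary, $\delta=0$. Integrating in $X'$ against $\hat\mu$ gives $P_n\phi(X)\to\int\phi\,d\hat\mu$.

It follows that $\hat\mu$ is the only stationary measure of $P_1$. It is therefore ergodic, is stationary for every $P_t$, and has the stated moments for every $p$. The map $(s,X)\mapsto P_s\phi(X)$ is jointly continuous, so the convergence extends to real times. This proves (i).

Let $\bar\lambda$ be the right side of (20). It is finite by (11). Define
$$h(X)=\mathbb P\Big(\frac1n\log\|\xi_n\|\to\bar\lambda\Big),$$
for the solution starting from $X$. Birkhoff's theorem gives $h=1$ almost everywhere with respect to $\hat\mu$.

Take $r$ from Proposition 5 with $\epsilon=\frac14$. A successful coupling preserves the growth rate. Proposition 4 gives $\hat\mu(\mathcal B_r)>0$, so $h=1$ somewhere in $\mathcal B_r$. Hence $h(X_*)\ge\frac34$, and then $h\ge\frac12$ on all of $\mathcal B_r$.

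Since $h=P_nh$, Proposition 4 gives $h\ge\alpha/2$ everywhere. By Lévy's zero-one law, $h(X_n)$ converges almost surely to the indicator of the event defining $h$. Thus $h\equiv1$.

For $n\le t\le n+1$, the bound (9) gives $\|\xi_{n+1}\|/Z_n\le\|\xi_t\|\le Z_n\|\xi_n\|$. By (6) and (7), the second moments of $\log Z_n$ are bounded, so $\log Z_n=o(n)$ almost surely. This proves (iii) with $\bar\lambda$ in place of $\lambda$. In particular $\lambda\ge\bar\lambda>-\infty$.

Finally, $J_1$ is compact and $\log^+\|J_1\|$ is integrable in the stationary setting. By Ruelle's multiplicative ergodic theorem [22], the vectors with growth rate less than $\lambda$ almost surely form a proper closed subspace of $H$. Some member of a fixed countable basis therefore grows at rate $\lambda$. Almost surely every member of that basis grows at rate $\bar\lambda$, so $\lambda=\bar\lambda$. ∎

For $\gamma=0$, the theorem says that a diffusing scalar stirred by this flow decays at one exact exponential rate, whatever its initial value. For $\gamma=1$ and $\kappa=\nu$, it expresses the top exponent of the flow itself as the stationary average (20). It does not determine the sign of that average, and it gives no rate for the convergence in (i).
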